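\documentclass[11pt]{amsart}
\usepackage[top=3cm, bottom=3.5cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{thm}{Theorem}
\DeclareMathOperator\Ree{Re}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Ric{Ric}

\begin{document}

\title[Collapsing on class VII surfaces]{Collapsing of the continuity equation and the Chern-Ricci flow on class VII surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniform H\"older estimates for potentials and distances at every finite-time singularity of the continuity equation and of the Chern-Ricci flow on minimal class VII surfaces. For non-K\"ahler Gauduchon initial metrics on any minimal surface, we show that every Gromov-Hausdorff limit at a finite singular time is a finite graph with at most $b_1$ independent cycles, with real trees attached. Every finite connected graph with at most one cycle occurs for the continuity equation on primary Hopf surfaces and on certain class VII surfaces with $b_2>0$.
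\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The Analytic Minimal Model Program of Song-Tian \cite{st17} seeks to recover the structure of a K\"ahler manifold from the singularities of the K\"ahler-Ricci flow. On a K\"ahler surface, a finite-time singularity either contracts $(-1)$-curves or collapses the surface to a point or a curve. La Nave-Tian \cite{nt16} proposed an elliptic version of this program, based on a continuity equation.

Both equations make sense for a Hermitian metric $\omega_0$ on a compact complex surface $X$. With $\Ric(\omega)=-i\partial\bar\partial\log\det g$, the continuity equation of Sherman-Weinkove \cite{sw20} is
\begin{align}\label{CE}
\omega_s=\omega_0-s\Ric(\omega_s),
\end{align}
and the Chern-Ricci flow of Gill \cite{gill11} and Tosatti-Weinkove \cite{tw15} is
\begin{align}\label{CRF}
\partial_s\omega_s=-\Ric(\omega_s).
\end{align}
Write $dd^c=i\partial\bar\partial$ and $\hat\omega_s=\omega_0-s\Ric(\omega_0)$. By \cite{sw20,tw15}, each equation has a unique solution on the maximal interval $[0,T)$, where
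\begin{align}\label{T}
T=\sup\{s>0:\hat\omega_s+dd^c\psi>0\text{ for some }\psi\in C^\infty(X)\}.
\end{align}
The solution is $\omega_s=\hat\omega_s+dd^c\varphi_s$, with $\varphi_s=s\log(\omega_s^2/\omega_0^2)$ for \eqref{CE} and $\varphi_s=\int_0^s\log(\omega_t^2/\omega_0^2)\,dt$ for \eqref{CRF}.

A main reason for studying these equations is to understand surfaces of class VII, that is, surfaces with $b_1=1$ and Kodaira dimension $-\infty$. The minimal ones are of three kinds.
\begin{itemize}
\item On Inoue surfaces with $b_2=0$ one has $T=\infty$. Normalized solutions with Gauduchon initial data converge to a circle \cite{ftwz16,at23,ss22}.
\item On Hopf surfaces $T<\infty$. Tosatti-Weinkove \cite{tw13} found explicit solutions which collapse to a circle, and conjectured this behavior for the flow from any initial metric \cite[Section 4.4]{tw22}. In the $dd^c$-classes of the standard and Gauduchon-Ornea metrics, the bounds $\operatorname{osc}\varphi_s\le C$ and $\omega_s\le C\omega_0$ were proved in \cite{tw15,edwards21} for \eqref{CRF} and by Shen-Smith \cite{ss22} for \eqref{CE}.
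\item When $b_2>0$ one again has $T<\infty$. The volume tends to zero if $\omega_0$ is Gauduchon \cite{tw15}, and the Chern scalar curvature blows up \cite{gs15,lss23}. Angella-Corr\^ea \cite{ac26} constructed immortal flows on the complement of the rational curves in certain Kato surfaces. On the compact surface we know of no earlier diameter bound or description of a limit.
\end{itemize}

In this paper we treat the two finite-time cases together, with no special reference metric and no use of the classification of class VII surfaces. We assume that $T<\infty$ and that one of the following holds:
\begin{itemize}
\item[(A)] $X$ is a minimal class VII surface and $\omega_0$ is any Hermitian metric.
\item[(B)] $X$ is any compact complex surface, $\omega_0$ is Gauduchon ($dd^c\omega_0=0$) but not K\"ahler, and $\int_E\hat\omega_T>0$ for every $(-1)$-curve $E$.
\end{itemize}
The last condition says that no $(-1)$-curve shrinks to zero area, and it is vacuous if $X$ is minimal. In particular (B) covers every Gauduchon metric on a Hopf surface or on a minimal class VII surface with $b_2>0$.

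\begin{thm}\label{Thm1}
Let $\omega_s$ solve \eqref{CE} or \eqref{CRF} with $T<\infty$, and assume \textup{(A)} or \textup{(B)}. There are $C>0$ and $\beta\in(0,1)$ such that for all $s\in[0,T)$
\begin{enumerate}
\item $\|\varphi_s-\sup_X\varphi_s\|_{C^\beta(X)}\le C$
\item $d_{\omega_s}\le C\,d_{\omega_0}^{\beta/2}$
\item $|\varphi_s|\le C$ in the case of the flow.
\end{enumerate}
In particular, the spaces $(X,\omega_s)$ have bounded diameter and form a precompact family in the Gromov-Hausdorff topology.
\end{thm}

\noindent Diameter bounds for the Chern-Ricci flow in some non-collapsing situations are due to Tosatti-Weinkove \cite{tw13} and Sun \cite{sun26}. Our main result describes the collapsed limits. Recall that an $\mathbb R$-tree is a geodesic space containing no simple closed curve. We count a point as a graph and as an $\mathbb R$-tree.

\begin{thm}\label{Thm2}
Let $\omega_s$ solve \eqref{CE} or \eqref{CRF} with $T<\infty$, and assume \textup{(B)}. Then
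\begin{enumerate}
\item $C^{-1}(T-s)\le\int_X\omega_s^2\le C(T-s)$. For \eqref{CE} and $s\ge T/2$, the same bounds hold pointwise for $\omega_s^2/\omega_0^2$.
\item There is exactly one positive current of the form $S=\hat\omega_T+dd^cu_T$. If $\sup_Xu_T=0$, then $\varphi_s-\sup_X\varphi_s\to u_T$ in $C^{\beta'}(X)$ as $s\to T$, for every $\beta'<\beta$.
\item Let $Z$ be the Gromov-Hausdorff limit of $(X,\omega_{s_j})$ for some $s_j\to T$. There is a finite connected graph $\Gamma\subset Z$ with $b_1(\Gamma)\le b_1(X)$ such that the closure of each component of $Z\setminus\Gamma$ is an $\mathbb R$-tree meeting $\Gamma$ in one point.
\end{enumerate}
In particular, $Z$ has topological dimension at most one. If $X$ is of class VII, then $Z$ is an $\mathbb R$-tree or a circle with $\mathbb R$-trees attached.
\end{thm}

\noindent By part \textit{(2)}, the two equations converge to the same current. The assumption $d\omega_0\ne0$ is essential. The K\"ahler-Ricci flow can collapse a minimal ruled surface onto its base \cite{ssw13}, and by part \textit{(3)} this never happens from a non-K\"ahler Gauduchon metric.

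One might expect the trees to be an artifact of the proof. For the continuity equation they are not. In the next statement, parabolic and hyperbolic Inoue surfaces are the minimal class VII surfaces with $b_2>0$ known by these names \cite{nakamura84}.

\begin{thm}\label{Thm3}
Let $X$ be a primary Hopf surface, or a parabolic or hyperbolic Inoue surface with $b_2(X)$ even. Let $\Gamma$ be a finite connected graph with $b_1(\Gamma)\le1$. There is a Gauduchon metric $\omega_0$ on $X$ for which the solution of \eqref{CE} converges in the Gromov-Hausdorff sense, as $s\to T$, to a space homeomorphic to $\Gamma$.
\end{thm}

\noindent On these surfaces, Theorems \ref{Thm2} and \ref{Thm3} thus determine exactly which finite graphs arise, up to homeomorphism, as limits of \eqref{CE} with Gauduchon initial data. We do not prove Theorem \ref{Thm3} for the flow. We also do not prove that the space $Z$ in Theorem \ref{Thm2} is always independent of the sequence $s_j$.

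Theorems \ref{Thm1} and \ref{Thm2} rest on the following observation. Although $\hat\omega_T$ cannot be made positive by adding a form $dd^c\psi$, it can be made positive by adding the $(1,1)$-part of an exact form. This weaker positivity, which is that of the Aeppli class in the Gauduchon case, is enough for an a priori estimate.

\begin{thm}\label{Thm4}
Let $(X,\omega_0)$ be a compact Hermitian surface and $A\ge1$. Let $\theta$ be a smooth real $(1,1)$-form and $\gamma$ a smooth real $1$-form with
\begin{align}\label{Aeppli}
\|\theta\|_{C^2}+\|\gamma\|_{C^0}\le A,\qquad\theta+(d\gamma)^{1,1}\ge A^{-1}\omega_0.
\end{align}
Suppose that $u$ is smooth, $\sup_Xu=0$, $\omega=\theta+dd^cu>0$ and $\omega^2\le A\omega_0^2$. Then
\begin{enumerate}
\item $\int_{B_{\omega_0}(x,r)}\omega\wedge\omega_0\le Cr^{2+\beta}$ for all $x\in X$ and $r>0$
\item $\|u\|_{C^\beta(X)}\le C$
\item $d_\omega\le C\,d_{\omega_0}^{\beta/2}$
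\end{enumerate}
where $C>0$ and $\beta\in(0,1)$ depend only on $X$, $\omega_0$ and $A$.
\end{thm}

\noindent For a fixed positive form $\theta$, part \textit{(2)} is due to Ko\l odziej \cite{kol08} in the K\"ahler case and to Ko\l odziej-Nguyen \cite{kn18} in the Hermitian case; see also \cite{ddghkz}. Y. Li \cite{li21} observed that such estimates control distances. The point of Theorem \ref{Thm4} is that $\int_X\omega^2$ may tend to zero.

Section \ref{s2} collects the known results that we use. Theorem \ref{Thm4} is proved in Section \ref{s3}, and Theorems \ref{Thm1}, \ref{Thm2} and \ref{Thm3} are proved in Sections \ref{s4}, \ref{s5} and \ref{s6} respectively.

\section{Preliminaries}\label{s2}

\noindent Surfaces are connected, and $C$ denotes a uniform constant which may change from line to line. We set $d^c=\frac i2(\bar\partial-\partial)$, so that $dh\wedge d^ch=i\partial h\wedge\bar\partial h$. For a real function $h$, a real $1$-form $a$, a $(1,1)$-form $\omega\ge0$ and $t>0$, the Cauchy-Schwarz inequality gives
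\begin{align}\label{CS}
|dh\wedge a\wedge\omega|\le t^{-1}dh\wedge d^ch\wedge\omega+t\,ia^{1,0}\wedge a^{0,1}\wedge\omega.
\end{align}

A quasi-plurisubharmonic function $u$ is \emph{$\theta$-psh} if $\theta+dd^cu\ge0$. Here $\theta$ is continuous but need not be closed. We use the following facts.
\begin{itemize}
\item If $dd^cu\ge-C_0\omega_0$ and $\sup_Xu=0$, then
\begin{align}\label{Tian}
\int_Xe^{-\mu_0u}\omega_0^2\le C
\end{align}
with $\mu_0,C>0$ depending only on $X,\omega_0,C_0$. This is the H\"ormander-Tian inequality \cite{tian87}.
\item A bounded $\theta$-psh function on $X$ is a decreasing limit of smooth $(\theta+\epsilon_j\omega_0)$-psh functions with $\epsilon_j\to0$ \cite[Theorem 2]{bk07}.
\item Let $U(z,\zeta)$ be $\theta$-psh on the product of a ball and a half-plane $\{\Ree\zeta<a\}$, where $\theta$ is pulled back from the ball. If $U$ is bounded below and independent of $\operatorname{Im}\zeta$, then $\inf_\zeta U(z,\zeta)$ is $\theta$-psh. This is Kiselman's minimum principle \cite{kis78}. One reduces to $\theta=0$ by replacing $\theta$, on small balls, with slightly larger forms with constant coefficients. The same reduction shows that maxima of $\theta$-psh functions are $\theta$-psh.
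\end{itemize}

We will also use Buchdahl's criterion \cite{buchdahl00}. Let $\omega_G$ be a Gauduchon metric and $\sigma$ a smooth real $(1,1)$-form with $dd^c\sigma=0$. If
\begin{align}\label{Buchdahl}
\int_X\sigma^2>0,\qquad\int_X\sigma\wedge\omega_G>0,\qquad\int_Y\sigma>0
\end{align}
for every irreducible curve $Y$ with $Y^2<0$, then $\sigma+dd^c\psi>0$ for some smooth $\psi$.

The following substitute for the $dd^c$-lemma is well known.

\begin{proposition}\label{ddc}
Let $\omega_G$ be a Gauduchon metric and $R$ an exact real $(1,1)$-current with $\int_XR\wedge\omega_G=0$. Then $R=dd^cv$ for a distribution $v$, which is smooth if $R$ is.
\end{proposition}
\begin{proof}
The elliptic operator $v\mapsto dd^cv\wedge\omega_G$ has index zero and its kernel consists of the constants. Since $dd^c\omega_G=0$, its image consists of the currents of integral zero. Choose $v$ with $(R-dd^cv)\wedge\omega_G=0$. Then $R-dd^cv$ is closed and anti-self-dual, hence harmonic. It is also exact, so it vanishes.
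\end{proof}

Finally, let $\omega,\chi$ be Hermitian metrics with $d\omega=d\chi$, and let $\Delta_\omega=\tr_\omega dd^c$. Let $\kappa$ bound the norm of the Chern curvature of $\chi$ and the squared norm of its torsion, both measured with $\chi$. Cherrier's computation \cite{cherrier}, in the form recorded in \cite[Section 2]{ss22}, gives for $H=\tr_\chi\omega$
\begin{align*}
\Delta_\omega H\ge-\tr_\chi\Ric(\omega)-C\kappa(1+H)\tr_\omega\chi+H^{-1}|\partial H+\tau|^2_\omega,
\end{align*}
where $\tau$ is a trace of the torsion of $\chi$ and $C$ is universal. We have $|\tau|_\omega^2\le C\kappa\tr_\omega\chi$ and $(1+H)^{-1}|\partial H|_\omega^2\le H^{-1}|\partial H+\tau|_\omega^2+|\tau|_\omega^2$. Therefore
\begin{align}\label{Cherrier}
\Delta_\omega\log(1+H)\ge-\frac{\tr_\chi\Ric(\omega)}{1+H}-C\kappa\tr_\omega\chi.
\end{align}

\section{H\"older estimates}\label{s3}

\noindent This section proves Theorem \ref{Thm4}, and all constants depend only on $X,\omega_0,A$. We construct a weight which is large where $\omega$ concentrates, and use \eqref{Aeppli} to bound its exponential integral against $\omega\wedge\omega_0$. It follows that the concentration set has small projections to the coordinate axes. A barrier argument then removes this set.

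By \eqref{Tian}, $\|u\|_{L^1}\le C$, and so $\int_X\omega\wedge\omega_0\le C$ after integrating by parts. Fix finitely many holomorphic charts, indexed by $j$, each containing the closed Euclidean ball $\bar B_4$, such that the balls $B_1$ cover $X$. In a given chart let $v=u+K_0(|z|^2-16)$, with $K_0$ so large that on $B_4$
\begin{align}\label{v}
v\le u\le0,\qquad\omega\le dd^cv\le\omega+C\omega_0,\qquad\int_{B_4}(|v|+\Delta v)\le C.
\end{align}
Balls, integrals and $\Delta$ in a chart are Euclidean. Let $m(z,t)$ be the mean of $v$ over $\partial B(z,t)$, and set
\begin{align*}
\nu(z,t)=t\,\partial_tm(z,t)=\frac1{2\pi^2t^2}\int_{B(z,t)}\Delta v.
\end{align*}
Since $v$ is plurisubharmonic, $\nu$ is nonnegative and nondecreasing in $t$.

For $0<c\le1/4$ define, on the ball $\bar B_2$ of the $j$th chart,
\begin{align}\label{wj}
w_j(z)=\inf_{0<t\le c}\left\{\frac1c\Big(\max_{\bar B(z,t)}u-u(z)+K_1t\Big)+\log\frac ct\right\}\ge0,
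\end{align}
where $K_1$ is chosen below. Thus $u+cw_j$ is a Kiselman-Legendre transform of $u$, as in \cite{dem94,ddghkz}.

\begin{proposition}\label{Weight}
There are constants $K_1,K_2,C$ such that for every $0<c\le1/4$ there is a Lipschitz function $w$ on $X$ with $|w-w_j|\le C$ on each $\bar B_2$ and
\begin{align}\label{wprop}
dd^cw\ge-c^{-1}\omega-K_2\omega_0,\qquad\int_Xe^{w/4}\omega_0^2\le Cc^{-1}.
\end{align}
\end{proposition}
\begin{proof}
For $|h|\le1$ let $F(z,\zeta)=z+e^\zeta h$, and write $t=|e^\zeta|<c$. Then
\begin{align*}
dd^c(u\circ F)\ge-F^*\theta\ge-\theta-Ct(\omega_0+i\,d\zeta\wedge d\bar\zeta),\qquad dd^ct=\frac t4\,i\,d\zeta\wedge d\bar\zeta.
\end{align*}
So $u\circ F+K_1t$ is $(\theta+Cc\,\omega_0)$-psh if $K_1$ is large. Take the maximum over $h$, add the pluriharmonic function $c\log(c/t)$, and apply the minimum principle. We find that $u+cw_j$ is $(\theta+Cc\,\omega_0)$-psh, that is, $dd^cw_j\ge-c^{-1}\omega-C\omega_0$. As $u$ is smooth, $w_j$ is an infimum of functions with a common Lipschitz constant, and so is Lipschitz.

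There is $L\ge1$ such that, at any point lying in the balls $\bar B_2$ of charts $i$ and $j$, the ball of radius $t/L$ in chart $i$ lies in the ball of radius $t$ in chart $j$, for all $t\le1/4$. Hence $w_i\le w_j+\log L$ there. Set
\begin{align*}
w=\max_j\big(w_j-(1+\log L)|z|^2\big),
\end{align*}
where the $j$th term uses the $j$th coordinate and is included only on its $\bar B_2$. Near $\partial B_2$ this term is smaller than the term of any chart whose $B_1$ contains the point. So $w$ is Lipschitz, $|w-w_j|\le C$, and the first inequality in \eqref{wprop} holds.

Let $v_r(z)$ be the mean of $v$ over $B(z,r)$. If $|h|\le t\le1/4$ and $r=\sqrt t$, then $v\le0$ gives
\begin{align*}
v(z+h)\le v_{r+t}(z+h)\le\Big(\frac r{r+t}\Big)^4v_r(z)\le v_r(z)+4\sqrt t\,|v_r(z)|.
\end{align*}
By Fubini's theorem and \eqref{v}, $\int_{B_2}\nu(z,r')\le Cr'^2$ for $r'\le r$, and so $\int_{B_2}(v_r-v)\le Cr^2$. Therefore
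\begin{align*}
\int_{B_2}\Big(\max_{\bar B(z,t)}u-u(z)\Big)\le C\sqrt t.
\end{align*}
If $k\ge0$ and $w_j(z)>k+K_1+1$, taking $t=ce^{-k}$ in \eqref{wj} shows that this integrand exceeds $c$. The set of such $z$ thus has measure at most $Cc^{-1}e^{-k/2}$, which gives the second inequality in \eqref{wprop}.
\end{proof}

\noindent The next step is the only one which uses the form $\gamma$. Integration against exponentials of the potential goes back, in the Hermitian setting, to \cite{cherrier,tw10}.

\begin{proposition}\label{Energy}
There are $\lambda,C>0$ such that $\int_{B_2}e^{\lambda w_j}\Delta v\le Cc^{-2}$ for all $0<c\le1/4$.
\end{proposition}
\begin{proof}
Let $W=\lambda w-\mu u$ with $\lambda,\mu\in(0,1)$. By \eqref{wprop} and $dd^cu=\omega-\theta$,
\begin{align*}
dd^ce^W\ge e^W\big(dW\wedge d^cW+\mu\theta-\lambda K_2\omega_0-2c^{-1}\omega\big)
\end{align*}
as currents. For Lipschitz $W$ this follows by local mollification. Now pair with $\omega$. Since $dd^c\omega=dd^c\theta$ is bounded and $\omega^2\le A\omega_0^2$, we get
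\begin{align}\label{E1}
\int_Xe^W\big(dW\wedge d^cW+\mu\theta-\lambda K_2\omega_0\big)\wedge\omega\le\frac Cc\int_Xe^W\omega_0^2.
\end{align}
By \eqref{Aeppli}, $\theta\wedge\omega\ge A^{-1}\omega_0\wedge\omega-d\gamma\wedge\omega$. Stokes' theorem, the identity $d\omega=d\theta$, and \eqref{CS} with $t=\mu$ give
\begin{align*}
\mu\int_Xe^Wd\gamma\wedge\omega
&=-\mu\int_Xe^WdW\wedge\gamma\wedge\omega+\mu\int_Xe^W\gamma\wedge d\theta\\
&\le\int_Xe^WdW\wedge d^cW\wedge\omega+C_1\mu^2\int_Xe^W\omega_0\wedge\omega+C\int_Xe^W\omega_0^2.
\end{align*}
Substituting in \eqref{E1}, the gradient terms cancel:
\begin{align}\label{E2}
\Big(\frac\mu A-C_1\mu^2-\lambda K_2\Big)\int_Xe^W\omega_0\wedge\omega\le\frac Cc\int_Xe^W\omega_0^2.
\end{align}
Fix first $\mu\le\mu_0/2$ and then $\lambda\le1/8$ so small that the coefficient on the left is positive. By the Cauchy-Schwarz inequality, \eqref{Tian} and \eqref{wprop}, we have $\int_Xe^W\omega_0^2\le Cc^{-1}$. Since $W\ge\lambda w_j-C$, the result follows from \eqref{E2} and \eqref{v}.
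\end{proof}

\noindent From now on let $N=1+5/\lambda$.

\begin{proposition}\label{BadSet}
For every $0<c\le1/4$ there is a compact set $G\subset\bar B_{3/2}$ whose projections to the two coordinate axes have area at most $Cc^2$, and such that
\begin{align}\label{good}
m(z,c^N)-v(z)\le8Nc\qquad\text{for }z\in\bar B_{3/2}\setminus G.
\end{align}
\end{proposition}
\begin{proof}
Let $r=c^N$ and $G_c=\{z\in\bar B_{3/2}:\nu(z,r)\ge4c\}$. If $z\in G_c$ and $y\in B(z,r)$, then $\nu(y,2r)\ge c$. By monotonicity of $\nu$, for $2r\le t\le c$,
\begin{align*}
\max_{\bar B(y,t)}u-u(y)\ge m(y,t)-v(y)-K_0t^2\ge c\log\frac t{2r}-K_0c.
\end{align*}
For $t\le2r$ we have $\log(c/t)\ge\log(c/2r)$. So $w_j(y)\ge\log(c/2r)-K_0$, which gives $e^{\lambda w_j}\ge C^{-1}c^{-5}$ on $B(z,r)$. Consequently
\begin{align*}
\int_{B(z,r)}e^{\lambda w_j}\Delta v\ge C^{-1}c^{-4}r^2.
\end{align*}
Take a maximal disjoint family of such balls, with $Q$ members. Proposition \ref{Energy} gives $Qr^2\le Cc^2$. The doubled balls cover $G_c$, so each projection of $G_c$ has area at most $Cc^2$.

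Let $G=\bigcup_{k\ge0}G_{2^{-k}c}$. Its projections also have area at most $Cc^2$. Since $v$ is smooth, $\nu(z,t)=O(t^2)$, so only finitely many of these sets are nonempty and $G$ is compact. Off $G$, monotonicity gives $\nu(z,t)\le8t^{1/N}$ for all $t\le c^N$. Integrating against $dt/t$ proves \eqref{good}.
\end{proof}

\noindent Sets with small projections carry small plurisubharmonic functions with large Hessian. This idea comes from the study of Catlin's property (P) by Sibony \cite{sibony87} and Boas \cite{boas88}. We use it to extend \eqref{good} across $G$.

\begin{proposition}\label{Barrier}
We have $|u|\le C$, and $m(z_0,c^N)-v(z_0)\le Cc$ for all $z_0\in\bar B_1$ and $0<c\le1/4$.
\end{proposition}
\begin{proof}
For $i=1,2$ choose a smooth function $0\le g_i\le1$, supported in the disc of radius $2$, which equals $1$ on the $i$th projection of $G$ and has $\int g_i\le Cc^2$. Let $b_i=\frac2\pi\log|\cdot|*g_i$ and $b(z)=b_1(z_1)+b_2(z_2)$. Since the logarithm is locally square integrable and $\|g_i\|_{L^2}\le Cc$,
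\begin{align*}
|b|\le Cc\ \text{ on }B_2,\qquad dd^cb=dd^c|z|^2\ \text{ at points of }G.
\end{align*}
Let $\Lambda=1+16K_0+\sup_X|u|$ and $r=c^N$, so that $m(z,r)-v(z)\le\Lambda$. Let $z_*$ be a maximum point on $\bar B(z_0,1/2)$ of
\begin{align*}
\Psi(z)=m(z,r)-v(z)+K_3\Lambda b(z)-4\Lambda|z-z_0|^2,
\end{align*}
where $K_3>4$.

Suppose that $z_*$ is an interior point lying in $G$. As $m(\cdot,r)$ is plurisubharmonic, $dd^cv\ge(K_3-4)dd^c|z|^2$ at $z_*$. For a large uniform $K_3$, this contradicts \eqref{v} and $\omega^2\le A\omega_0^2$. So either $z_*\notin G$, where \eqref{good} applies, or $|z_*-z_0|=1/2$. In both cases $\Psi(z_*)\le C\Lambda c$, and therefore
\begin{align}\label{absorb}
m(z_0,r)-v(z_0)\le C_2\Lambda c.
\end{align}

It remains to bound $\Lambda$. By \eqref{v}, $m(z_0,r)\ge v_r(z_0)\ge-Cr^{-4}$. Applying \eqref{absorb} at a minimum point of $u$, in a suitable chart, gives $\Lambda\le Cc^{-4N}+C_2\Lambda c$. One fixed choice of $c\le1/(2C_2)$ yields $\Lambda\le C$. Now \eqref{absorb} gives the result for every $c$.
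\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm4}]
Let $\beta=1/N$. For $z\in\bar B_1$ and $r\le4^{-N}$, Proposition \ref{Barrier} gives
\begin{align*}
\nu(z,r/2)\log2\le m(z,r)-v(z)\le Cr^\beta.
\end{align*}
With \eqref{v} and $\int_X\omega\wedge\omega_0\le C$, this proves \textit{(1)}.

In $\mathbb R^4$, the Newtonian potential of a compactly supported measure with mass at most $Cr^{2+\beta}$ on balls of radius $r$ is bounded in $C^\beta$. On $B_2$, the function $v$ differs from the potential of $\Delta v|_{B_2}$ by a bounded harmonic function. This proves \textit{(2)}.

For \textit{(3)} we argue as in \cite{li21}. The function $f=d_\omega(x,\cdot)$ satisfies $|df|^2_{\omega_0}\le C\tr_{\omega_0}\omega$ almost everywhere. So $\int_{B_r}|df|^2\le Cr^{2+\beta}$ on all balls, and Morrey's lemma bounds the $C^{\beta/2}$ seminorm of $f$.
\end{proof}

\section{Finite-time singularities}\label{s4}

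\noindent In this section and the next, $\omega_s$ solves \eqref{CE} or \eqref{CRF} with $T<\infty$, and $\alpha=\hat\omega_T$. We first verify the hypothesis \eqref{Aeppli}.

\begin{proposition}\label{Positivity}
Under \textup{(A)} or \textup{(B)} there is a smooth real $1$-form $\gamma$ with $\alpha+(d\gamma)^{1,1}>0$. Under \textup{(B)} we also have $\int_X\alpha\wedge\omega_0>0$ and $\int_X\alpha^2=0$.
\end{proposition}
\begin{proof}
By adjunction, an irreducible curve $Y$ with $Y^2<0$ is either a $(-1)$-curve or satisfies
\begin{align}\label{adj}
-\int_Y\Ric(\omega_0)=2\pi K_X\cdot Y\ge0.
\end{align}

Assume (B). Then $\int_Y\alpha>0$ for all irreducible $Y$ with $Y^2<0$. Also $\int_X\alpha\wedge\omega_0=\lim_{s\to T}\int_X\omega_s\wedge\omega_0\ge0$. If this limit were zero, then $\omega_s\to0$ as currents, which is impossible because $d\omega_s=d\omega_0\neq0$. Next, $\int_X\alpha^2=\lim_{s\to T}\int_X\omega_s^2\ge0$. If it were positive, Buchdahl's criterion would give $\alpha+dd^c\psi>0$. This is an open condition in $s$, so it would contradict \eqref{T}.

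Since $d\alpha\ne0$, there is a real $1$-form $a$ with $\int_X\alpha\wedge da>0$. The form $\sigma=\alpha+\delta(da)^{1,1}$ is $dd^c$-closed and has the same integrals over curves as $\alpha$. Moreover
\begin{align*}
\int_X\sigma^2=2\delta\int_X\alpha\wedge da+O(\delta^2).
\end{align*}
So $\sigma$ satisfies \eqref{Buchdahl} with $\omega_G=\omega_0$ for small $\delta>0$. Hence $\sigma+dd^c\psi>0$ for some $\psi$, and we take $\gamma=\delta a+d^c\psi$.

Assume (A), and choose a Gauduchon metric $\omega_G\le\omega_0$. Let $a$ be a closed real $1$-form which is not exact. Then $\eta=d(ia^{1,0}-ia^{0,1})=2i\,da^{1,0}$ is an exact real $(1,1)$-form. Suppose that $\int_X\eta\wedge\omega_G=0$. By Proposition \ref{ddc} we could add an exact form to $a$ to make $\eta=0$. Then $a^{1,0}$ would be a nonzero holomorphic $1$-form, contradicting $2h^{1,0}\le b_1=1$. So, changing the sign of $a$ if necessary, $\int_X\eta\wedge\omega_G>0$.

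For $\sigma=\omega_G-T\Ric(\omega_0)+k\eta$, the first two integrals in \eqref{Buchdahl} are affine functions of $k$ with positive slope. The third is positive by \eqref{adj}. For large $k$ we obtain $\alpha+k\eta+dd^c\psi\ge\sigma+dd^c\psi>0$ for some $\psi$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
The forms
\begin{align*}
\hat\omega_s+\frac sT(d\gamma)^{1,1}=\Big(1-\frac sT\Big)\omega_0+\frac sT\big(\alpha+(d\gamma)^{1,1}\big)
\end{align*}
are uniformly positive for $0\le s\le T$. At a spatial maximum of $\varphi_s$ we have $\omega_s\le\hat\omega_s\le C\omega_0$, and so $\varphi_s\le Cs$ for both equations. For \eqref{CE} this says that $\omega_s^2\le C\omega_0^2$. For \eqref{CRF} the same bound follows, as in \cite{tw15}, from the maximum principle and
\begin{align*}
(\partial_s-\Delta_{\omega_s})(s\dot\varphi_s-\varphi_s-2s)=-\tr_{\omega_s}\omega_0\le0.
\end{align*}
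Theorem \ref{Thm4} with $\theta=\hat\omega_s$ now gives \textit{(1)} and \textit{(2)}.

For \textit{(3)}, fix $0<s_1<T$, let $u=\varphi_{s_1}-\sup_X\varphi_{s_1}$, and set
\begin{align*}
\psi_s=\frac s{s_1}u+2\int_0^s\log\Big(1-\frac t{s_1}\Big)dt,\qquad0\le s<s_1.
\end{align*}
Then $\hat\omega_s+dd^c\psi_s\ge(1-s/s_1)\omega_0$ and $\dot\psi_s\le2\log(1-s/s_1)$. So $\psi$ is a subsolution of the scalar flow with $\psi_0=0$, and $\varphi_s\ge\psi_s$. Letting $s\to s_1$ gives $\varphi_{s_1}\ge u-2s_1\ge-C$.
\end{proof}

\section{Collapsed limits}\label{s5}

\noindent Throughout this section we assume (B). We have $\hat\omega_s=(1-s/T)\omega_0+(s/T)\alpha$ and $\int_X\omega_s^2=\int_X\hat\omega_s^2$, so the volume bounds in Theorem \ref{Thm2} follow from Proposition \ref{Positivity}. For \eqref{CE} and $s\ge T/2$, the function $\log(\omega_s^2/\omega_0^2)=\varphi_s/s$ has bounded oscillation by Theorem \ref{Thm1}. This proves part \textit{(1)}.

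By Theorem \ref{Thm1}, the functions $\varphi_s-\sup_X\varphi_s$ are precompact in $C^{\beta'}$, and their limits as $s\to T$ are $\alpha$-psh. Part \textit{(2)} therefore follows from the next proposition. The integration by parts in its proof is modelled on B\l ocki's uniqueness argument \cite{blocki03}.

\begin{proposition}\label{Unique}
Any two $\alpha$-psh functions differ by a constant.
\end{proposition}
\begin{proof}
First let $u,v$ be smooth functions such that $\omega_u=\alpha+\epsilon\omega_0+dd^cu$ and $\omega_v=\alpha+\epsilon\omega_0+dd^cv$ are nonnegative, where $0<\epsilon\le1$. Constants may depend on a bound for $|u|+|v|$. Both forms are $dd^c$-closed, and the integrals of $\omega_u^2$, $\omega_u\wedge\omega_v$ and $\omega_v^2$ all equal $\int_X(\alpha+\epsilon\omega_0)^2\le C\epsilon$.

Put $h=u-v$ and $\sigma=\omega_u+\omega_v$. Since $\int_Xdd^c(h^2)\wedge\sigma=\int_Xdd^c(u^2)\wedge\sigma=0$, we have
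\begin{align*}
\int_Xdh\wedge d^ch\wedge\sigma&=\int_Xh(\omega_v^2-\omega_u^2)\le C\epsilon,\\
\int_Xdu\wedge d^cu\wedge\sigma&=\int_Xu(\alpha+\epsilon\omega_0-\omega_u)\wedge\sigma\le C.
\end{align*}
Let $a=\gamma-d^cu$, with $\gamma$ from Proposition \ref{Positivity}. Then $\omega_u+(da)^{1,1}\ge C^{-1}\omega_0$ and $\int_Xia^{1,0}\wedge a^{0,1}\wedge\sigma\le C$. By Stokes' theorem and \eqref{CS} with $t=\sqrt\epsilon$,
\begin{align*}
C^{-1}\int_Xdh\wedge d^ch\wedge\omega_0
&\le\int_Xdh\wedge d^ch\wedge(\omega_u+da)\\
&=\int_Xdh\wedge d^ch\wedge\omega_u+\int_Xdh\wedge a\wedge(\omega_u-\omega_v)\le C\sqrt\epsilon.
\end{align*}

Applying this to the smooth approximations of Section \ref{s2}, we see that any two bounded $\alpha$-psh functions differ by a constant. A bounded one, say $u_T$, exists by Theorem \ref{Thm1}. If $v$ is any $\alpha$-psh function, then $\max(v,u_T-k)-u_T$ is constant for every $k$. Hence $v-u_T$ is constant.
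\end{proof}

\noindent We turn to part \textit{(3)}. Write $\omega_j=\omega_{s_j}$ and $d_j=d_{\omega_j}$ for $j\ge1$. By Theorem \ref{Thm1} and the Arzel\`a-Ascoli theorem, we may assume that $d_j$ converges uniformly to a continuous pseudometric $d_\infty$. Then $Z$ is the quotient of $X$ by the relation $d_\infty=0$. It is a compact geodesic space, and the projection $\pi:X\to Z$ is H\"older continuous.

\begin{proposition}\label{Jacobian}
Let $f,g$ be pullbacks by $\pi$ of Lipschitz functions on $Z$. Then $f,g\in W^{1,2}(X)$ and $df\wedge dg=0$.
\end{proposition}
\begin{proof}
We may assume that $f,g$ are $1$-Lipschitz for $d_\infty$. The functions $f_j(x)=\min_y(f(y)+d_j(x,y))$ are $1$-Lipschitz for $d_j$ and converge uniformly to $f$. They are bounded in $W^{1,2}(X,\omega_0)$, because $|df_j|_{\omega_0}^2\le C\tr_{\omega_0}\omega_j$. Define $g_j$ in the same way. Then $f,g\in W^{1,2}$, and the forms $R_j=df_j\wedge dg_j=d(f_j\,dg_j)$ converge as currents to $R=d(f\,dg)=df\wedge dg$.

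Since $|R_j|_{\omega_j}\le C$, we have almost everywhere
\begin{align}\label{Rj}
R_j^{2,0}\wedge R_j^{0,2}\le C\omega_j^2,\qquad|R_j\wedge\omega_j|\le C\omega_j^2,\qquad R_j^{1,1}\ge-C\omega_j.
\end{align}
Recall that $\int_X\omega_j^2\to0$. The $L^2$ norm of a $(2,0)$-form does not depend on the metric, so the first inequality shows that $R$ has type $(1,1)$. As $R_j$ is exact and $\omega_j-\omega_0$ is closed, the second gives
\begin{align*}
\int_XR\wedge\omega_0=\lim_j\int_XR_j\wedge\omega_0=\lim_j\int_XR_j\wedge\omega_j=0.
\end{align*}
So $R=dd^cv$ by Proposition \ref{ddc}. The third inequality in \eqref{Rj} gives $\alpha+dd^c(u_T+v/C)\ge0$. By Proposition \ref{Unique}, $v$ is constant and $R=0$.
\end{proof}

\noindent Maps with vanishing Jacobians are known to factor through trees in other settings; see Wenger-Young \cite{wy14}. Here we need to count cycles.

\begin{proposition}\label{Cycles}
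Every finite connected graph $\Gamma$ topologically embedded in $Z$ satisfies $b_1(\Gamma)\le b_1(X)$.
\end{proposition}
\begin{proof}
Let $k=b_1(\Gamma)$. Choose loops $\ell_1,\dots,\ell_k$ in $\Gamma$ and continuous maps $F_1,\dots,F_k$ from $\Gamma$ to the unit circle in $\mathbb R^2$ such that $F_p\circ\ell_q$ has winding number $\delta_{pq}$. Extend the $F_p$ to maps $Z\to\mathbb R^2$ and approximate uniformly. We may then assume that they are Lipschitz on $Z$, with $|F_p|>1/2$ on $\Gamma$ and the same winding numbers.

Each $\ell_q$ is a uniform limit of projections of piecewise smooth loops in $X$. To see this, subdivide $\ell_q$ finely, lift the division points, and join consecutive lifts by minimizing $d_j$-geodesics with $j$ large. So there are loops $\tilde\ell_q$ in $X$ along which $|F_p\circ\pi|>1/2$ and $F_p\circ\pi$ has winding number $\delta_{pq}$.

Let $\eta$ be a smooth $1$-form on $\mathbb R^2$ equal to $d\arg/2\pi$ outside the disc of radius $1/4$. The map $F_p\circ\pi$ is continuous and lies in $W^{1,2}$. So $\eta_p=(F_p\circ\pi)^*\eta$ is an $L^2$ form, and smooth approximation gives $d\eta_p=(F_p\circ\pi)^*d\eta$. This vanishes by Proposition \ref{Jacobian}.

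Write $\eta_p=\eta_p'+dh_p$, with $\eta_p'$ smooth and closed and $h_p\in W^{1,2}(X)$. Near the loops, $h_p$ is locally the difference of a branch of $\arg(F_p\circ\pi)/2\pi$ and a primitive of $\eta'_p$. It is thus continuous there, and since it is single valued we get $\int_{\tilde\ell_q}\eta_p'=\delta_{pq}$. Hence the classes of $\eta_1',\dots,\eta'_k$ are linearly independent in $H^1(X,\mathbb R)$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Thm2}]
By Proposition \ref{Cycles} we can choose a finite connected graph $\Gamma\subset Z$ with $b_1(\Gamma)$ maximal. Let $U$ be a component of $Z\setminus\Gamma$. It is open and arcwise connected.

All shortest paths from points of $U$ to $\Gamma$ end at the same point $p$. Otherwise an arc through $U$ would join two distinct points of $\Gamma$, and adding it would increase $b_1(\Gamma)$. It follows that $\bar U=U\cup\{p\}$, and so $\bar U$ is geodesically convex. It contains no simple closed curve, since we could add such a curve to $\Gamma$, together with a shortest path from it to $p$. So $\bar U$ is an $\mathbb R$-tree.

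There are at most countably many components $U$. The sum theorem of dimension theory then gives $\dim Z\le1$.
\end{proof}

\section{Hopf and Inoue surfaces}\label{s6}

\noindent Let $X$ and $\Gamma$ be as in Theorem \ref{Thm3}. In the explicit Hopf solution of \cite{tw13}, the limit form has rank one, and the spheres collapse because its kernel is bracket generating on them. We will prescribe a different kernel and construct the limit form from it.

We use three standard properties of $X$ \cite{kato77,nakamura84}.
\begin{itemize}
\item It contains a global spherical shell, that is, a holomorphically embedded neighborhood of $S^3\subset\mathbb C^2$ with connected complement.
\item It has a nonzero effective anticanonical divisor.
\item There is a basis $e_1,\dots,e_{b_2}$ of $H^2(X,\mathbb Z)$ with $e_i\cdot e_j=-\delta_{ij}$ and $c_1=-\sum e_i$. Also $c_2=b_2$.
\end{itemize}

A \emph{collar} is a smoothly embedded copy of $M\times[0,1]$, where $M$ is a closed connected $3$-manifold, such that the complex tangent lines form a bracket generating distribution on every level $M\times\{t\}$. We write $f$ for the projection to $[0,1]$. A collar is \emph{spherical} if its levels are concentric spheres in the shell. It is \emph{mixed} if the Levi form takes both signs on every level.

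There is a mixed collar in $\mathbb C^2$ whose levels bound copies of $S^1\times B^3$. Indeed, take the boundary of a tube around a circle, push in a small cap to create a strictly concave point, and approximate in $C^2$ by a real analytic hypersurface $M$. Being compact, $M$ also has a strictly convex point. A compact real analytic subset of $\mathbb C^n$ contains no germ of a complex curve \cite{df78}. By Nagano's theorem \cite{nagano66}, the Lie algebra generated by the complex tangent fields of $M$ has an integral manifold through each point. This cannot be a complex curve, so it has dimension three. Bracket generation and the sign condition both persist on nearby hypersurfaces.

A finite family of disjoint collars in $X$ has a dual graph, with an edge for each collar and a vertex for each component of the complement. We call these components \emph{regions}. There is a continuous map $q$ from $X$ onto the dual graph, whose fibers are the closures of the regions and the interior levels of the collars.

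\begin{proposition}\label{LineField}
There are disjoint collars in $X$ and a smooth complex line subbundle $D\subset TX$ such that
\begin{enumerate}
\item the dual graph is homeomorphic to $\Gamma$, the collars on its cycle (if any) are spherical, and all others are mixed
\item on each collar, $D$ consists of the complex tangent lines of the levels
\item on each region, $D$ is bracket generating.
\end{enumerate}
\end{proposition}
\begin{proof}
The class $l=e_1+\dots+e_{b_2/2}$ satisfies $l\cdot(c_1-l)=c_2$. Smooth complex vector bundles on a closed oriented $4$-manifold are classified by their rank and Chern classes. So $TX$ splits as a sum of line bundles, and some line field $D$ exists.

Choose an embedded loop crossing the shell once. Over a tubular neighborhood $S^1\times B^3$, trivialize $TX$ so that $D$ is constant. We may replace $D$ there by any map $B^3\to\mathbb{CP}^1$ which equals this constant near $\partial B^3$. This changes the class of $D|_{S^3}$ in $\pi_3(\mathbb{CP}^1)=\mathbb Z$ by an arbitrary integer. After such a change and a homotopy, $D$ is tangent to the spheres near $S^3$. If $\Gamma$ has a cycle with $k$ edges, choose $k$ disjoint spherical collars there. Otherwise choose none.

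The rest of $\Gamma$ is obtained by attaching pendant edges one at a time. To attach one, take a small coordinate ball $B$ in the appropriate region and place a scaled copy of the mixed collar inside it. On $B$ write $D=\ker a^{1,0}$, where $a$ is a nowhere vanishing real $1$-form. We need a nowhere vanishing $1$-form equal to $a$ near $\partial B$ and to $df$ near the collar. The obstruction is the total index in each of the two components of the complement of the collar in $B$. For the inner component it is $\chi(S^1\times B^3)=0$, by the Poincar\'e-Hopf theorem. The two indices add up to that of $a$ on $B$, which is zero. So the form exists, and we obtain \textit{(1)} and \textit{(2)}.

For \textit{(3)}, choose local holomorphic coordinates in which $D^{1,0}$ is spanned by $\xi=\partial_1+b\,\partial_2$. Let $V=\xi+\bar\xi$, $Y_1=i[\bar\xi,\xi]$ and $Y_{k+1}=[V,Y_k]$. Then $Y_k=y_k\partial_2+\bar y_k\partial_{\bar2}$, where
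\begin{align*}
y_k=iV^{k-1}\bar\xi b+(\text{a function of the $(k-1)$-jet of }b).
\end{align*}
So $(y_1,\dots,y_6)$ is a submersion from the space of $6$-jets to $\mathbb C^6$. The sextuples which do not span $\mathbb C$ over $\mathbb R$ form a set of real codimension $5$. Hence the $6$-jets of line fields whose brackets of length at most $7$ fail to span $TX$ form a real algebraic set of codimension at least $5$. By Thom's transversality theorem, a perturbation of $D$ on the open regions avoids this set. We take the perturbation so small in the Whitney topology that it extends smoothly by zero over the collars.
\end{proof}

\noindent Next we construct the limit form.

\begin{proposition}\label{LimitForm}
There is a smooth $(1,1)$-form $S\ge0$ with kernel $D$ and $dd^cS=0$. For every smooth real $4$-form $\Xi$ with $\int_X\Xi=0$, the equation $dd^c\psi\wedge S=\Xi$ has a smooth solution.
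\end{proposition}
\begin{proof}
Fix a volume form $\Omega$ and a smooth form $S_0\ge0$ with kernel $D$, and set $P\psi=dd^c\psi\wedge S_0/\Omega$. If $V_1$ is a nonvanishing local section of $D$, then $P$ is a positive function times
\begin{align*}
2\,dd^c\psi(V_1,V_2)=(V_1^2+V_2^2+V_0)\psi,\qquad V_2=JV_1,\quad V_0=J[V_1,V_2].
\end{align*}
The adjoint $P^*$ has the same form with $V_0$ replaced by $-V_0$, up to a section of $D$ and a term of order zero.

We check that $V_0,V_1,V_2$ and their brackets span $TX$. This is clear in the regions. On a collar, $V_1$ and $V_2$ generate $\ker df$. The function $V_0f$ represents the Levi form, and it is a nonvanishing multiple of the component of $[V_1,V_2]$ in $\ker df/D$. Bracket generation therefore implies that at each point some derivative $V_{i_1}\cdots V_{i_k}(V_0f)$ is nonzero, with $k\ge0$ and $i_1,\dots,i_k\in\{1,2\}$. Since $V_1f=V_2f=0$, this derivative equals $[V_{i_1},[\dots,[V_{i_k},V_0]]]f$. This gives the remaining direction.

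By H\"ormander's theorem \cite{hor67}, $P$ and $P^*$ are hypoelliptic and satisfy subelliptic estimates. As $X$ is compact, $P(C^\infty(X))$ is the space of smooth functions orthogonal to $\ker P^*$.

No function $P\psi$ is positive everywhere, as one sees at a maximum of $\psi$. By the Hahn-Banach theorem, a nonzero positive measure annihilates the image of $P$. By hypoellipticity it equals $h\Omega$, with $h\ge0$ smooth and $P^*h=0$.

We claim that any nonnegative element of $\ker P^*$ with a zero vanishes identically. By the strong maximum principle \cite{bony69,hill70}, its zero set $F$ is invariant under the flows of sections of $D$ and under the forward flow of $-V_0$. By Chow's theorem, $F$ is a closed union of levels and regions. Trajectories of $-V_0$ cross every level of a mixed collar in both directions, including the two boundary levels. So if $F$ meets a mixed collar, it contains that collar and both adjacent regions. Trajectories cross all spherical levels in one and the same direction, so $F$ also propagates around the cycle. Thus $F=X$, which proves the claim.

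It follows that $h>0$. If $h'\in\ker P^*$, applying the claim to $h'-h\min_X(h'/h)$ shows that $h'$ is a multiple of $h$. Hence $S=hS_0$ has the required properties.
\end{proof}

Let $Y$ be the anticanonical divisor. For any volume form $\Omega$, put $\rho=-dd^c\log\Omega$. The Poincar\'e-Lelong formula and $dd^cS=0$ give
\begin{align}\label{degree}
\int_X\rho\wedge S=2\pi\int_YS>0.
\end{align}
The inequality is strict because the brackets of $D$ span at least three dimensions at every point, so no curve is tangent to $D$. By Proposition \ref{LimitForm} we can choose $\Omega$ so that $\rho\wedge S>0$, which means that $\rho$ is positive on $D$. Then there is $T>0$ such that $S+\epsilon\rho>0$ for $0<\epsilon\le T$. We take the Gauduchon metric
\begin{align*}
\omega_0=S+T\rho.
\end{align*}
Since $S^2=0$, the number $T$ is the maximal time \eqref{T}. With $\epsilon=T-s$, the solution of \eqref{CE} satisfies
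\begin{align}\label{scalar}
\omega_s=S+\epsilon\rho+dd^c\varphi,\qquad\omega_s^2=e^{\varphi/s}\Omega.
\end{align}

\begin{proposition}\label{Asymptotics}
As $\epsilon\to0$,
\begin{align*}
(1-C\sqrt\epsilon)(S+C^{-1}\epsilon\omega_0)\le\omega_s\le(1+C\sqrt\epsilon)(S+C\epsilon\omega_0).
\end{align*}
\end{proposition}
\begin{proof}
We look for an approximate solution $\tilde\varphi=s(\log\epsilon+b)+\epsilon\psi$, where $b=\sum_{k=0}^4b_k\epsilon^k$ is constant on $X$ and $\psi=\sum_{k=0}^4\psi_k\epsilon^k$. For such a function \eqref{scalar} reads
\begin{align*}
2S\wedge(\rho+dd^c\psi)+\epsilon(\rho+dd^c\psi)^2=\exp\Big(b+\frac{\epsilon\psi}{T-\epsilon}\Big)\Omega.
\end{align*}
At order zero this is $2S\wedge(\rho+dd^c\psi_0)=e^{b_0}\Omega$, which we can solve by \eqref{degree} and Proposition \ref{LimitForm}. At order $k\ge1$ it is $2S\wedge dd^c\psi_k=b_ke^{b_0}\Omega+\Xi_k$, where $\Xi_k$ depends only on earlier coefficients. We choose $b_k$ to make the integral of the right side vanish, and solve for $\psi_k$.

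Let $\chi=S+\epsilon(\rho+dd^c\psi)$. For small $\epsilon$, the form $\rho+dd^c\psi$ is bounded in $C^2$ and uniformly positive on $D$. Therefore
\begin{align}\label{chi}
(1-C\epsilon)S+C^{-1}\epsilon\omega_0\le\chi\le S+C\epsilon\omega_0,\qquad\chi^2=e^{\tilde\varphi/s+O(\epsilon^5)}\Omega.
\end{align}
Write $\omega=\omega_s=\chi+dd^cv$ with $v=\varphi-\tilde\varphi$. Evaluating at the extrema of $v$ gives $|v|\le C\epsilon^5$, and then $\omega^2/\chi^2=1+O(\epsilon^5)$.

We now use a maximum principle argument similar to the one for Inoue surfaces in \cite{ftwz16,ss22}. Since $\chi$ is bounded in $C^2$ and $\chi\ge C^{-1}\epsilon\omega_0$, we may take $\kappa=C\epsilon^{-3}$ in \eqref{Cherrier}. By \eqref{CE}, $\tr_\chi\Ric(\omega)\le s^{-1}\tr_\chi\omega_0\le C\epsilon^{-1}$. Also $\tr_\omega\chi\ge1$, by the bound on $\omega^2/\chi^2$. Thus
\begin{align*}
\Delta_\omega\big(\log(1+\tr_\chi\omega)-\epsilon^{-4}v\big)\ge(\epsilon^{-4}-C\epsilon^{-3})\tr_\omega\chi-2\epsilon^{-4}.
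\end{align*}
At a maximum point of the function in parentheses, $\tr_\omega\chi\le2+C\epsilon$, and so $\tr_\chi\omega=(\omega^2/\chi^2)\tr_\omega\chi\le2+C\epsilon$. Since $\epsilon^{-4}|v|\le C\epsilon$, we get $\tr_\chi\omega\le2+C\epsilon$ everywhere.

The eigenvalues of $\omega$ with respect to $\chi$ have sum at most $2+C\epsilon$ and product $1+O(\epsilon^5)$. They are therefore $1+O(\sqrt\epsilon)$, and the result follows from \eqref{chi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
As $\delta$ decreases to $0$, the distance functions of $S+\delta\omega_0$ decrease and are uniformly Lipschitz. So they converge uniformly to a continuous pseudometric $d_*$. By Proposition \ref{Asymptotics}, $d_{\omega_s}\to d_*$ uniformly as $s\to T$.

Curves tangent to $D$ have length tending to zero. By Chow's theorem and continuity, $d_*$ vanishes on each fiber of $q$. Conversely, suppose that $q(x)\ne q(y)$. There is $\delta_0>0$ such that every path from $x$ to $y$ has a subpath in some collar along which $f$ changes by at least $\delta_0$. On the collars $S\ge C^{-1}df\wedge d^cf$, so $d_*(x,y)>0$.

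The metric quotient of $(X,d_*)$ is therefore the image of the dual graph under a continuous bijection. By compactness it is homeomorphic to $\Gamma$.
\end{proof}

\end{document}
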